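# The Coulomb threshold for absolutely continuous spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $-\Delta+V$ has purely absolutely continuous positive spectrum in every dimension $d\ge2$ whenever $V=o(|x|^{-1})$, with no assumption on derivatives. For $d\ge4$ this is sharp up to a power of the logarithm: there are smooth potentials $V=O(|x|^{-1}\log^{110}|x|)$ with no absolutely continuous spectrum at all. For $d=2,3$ such potentials exist with $V=O(|x|^{-\rho})$ for every $\rho<3/4$. The one-dimensional threshold $\rho=1/2$ therefore fails in every higher dimension. The counterexamples also hold for Dirac operators.

## 1. Introduction

Let $H_V=-\Delta+V$ on $L^2(\mathbb R^d)$, with $V$ real and bounded. For which $\rho$ does the bound
$$|V(x)|\le C\langle x\rangle^{-\rho}\tag{1.1}$$
alone guarantee absolutely continuous (a.c.) spectrum?

### Previous results

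* For $\rho>1$ the positive spectrum is purely a.c. in every dimension (Kato [Ka], Agmon [Ag]).
* For $d=1$ the threshold is $1/2$. The a.c. spectrum survives for $\rho>1/2$ [CK, Re, DK] and can disappear for $\rho\le1/2$ [KLS]. Kiselev [Ki] excluded singular continuous spectrum for $\rho=1$.
* For $d\ge2$, long-range theory assumes oscillation or better decay of derivatives. For example, Arita and Ito [AI] exclude singular spectrum for Dirac operators with perturbations satisfying $|q|\lesssim |x|^{-(1+\epsilon)/2}$ and $|\partial_rq|\lesssim|x|^{-1-\epsilon}$. Denisov's survey [De] records that under (1.1) alone nothing was known, even for $\rho$ just below $1$.
* Near the Coulomb rate, Denisov obtained a.c. spectrum for almost every coupling constant when $d=3$ and $\int r\sup_{|x|=r}|V|^2dr<\infty$ (see [De]). Golénia and Mandich [GM] proved that spectral measures are Rajchman in a setting that includes $V=o(|x|^{-1})$. They left the absence of singular continuous spectrum open.
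* Simon [S2] conjectured that $\int|x|^{1-d}V^2<\infty$ preserves the a.c. spectrum, which would make $1/2$ the threshold in every dimension. Becker and Yang [BY] recently disproved this. For each $\sigma<1/3$ they construct a bounded $V$ with $\int|x|^{1-d+\sigma}V^2<\infty$ and pure point spectrum. Their theorem gives decay in angular average and leaves the pointwise question open.

### New results

**Theorem A.** *There is an absolute constant $C_*$ with the following property. Let $d\ge2$, let $V\in L^\infty(\mathbb R^d)$ be real, and suppose $\varepsilon_V:=\limsup_{|x|\to\infty}|x||V(x)|<\infty$. Then the spectrum of $H_V$ in $(C_*\varepsilon_V^2,\infty)$ is purely absolutely continuous. In particular, if $V=o(|x|^{-1})$, this holds on $(0,\infty)$.*

Fix $m\ge0$ and anticommuting Hermitian involutions $\alpha_1,\dots,\alpha_d,\beta$. Consider the Dirac operator with equal electric and mass perturbations,
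$$D_V=-i\alpha\cdot\nabla+m\beta+\tfrac12(1+\beta)V.$$
Put
$$\mathfrak w(x)=\begin{cases}\langle x\rangle^{-1}\log^{110}(2+|x|),&d\ge4,\\ \langle x\rangle^{-\rho}\ \text{ with any fixed }\rho\in(0,3/4),&d=2,3.\end{cases}$$
Let $\mathcal X$ be the Fréchet space of real $V\in C^\infty(\mathbb R^d)$ all of whose derivatives, including $V$ itself, are $o(\mathfrak w)$ at infinity. Its seminorms are $\sup|\nabla^lV|/\mathfrak w$.

**Theorem B.** *Let $d\ge2$. For all $V$ in a dense $G_\delta$ subset of $\mathcal X$, neither $H_V$ nor $D_V$ has any absolutely continuous spectrum. Moreover, $H_V$ has purely singular continuous spectrum on $(0,\infty)$, and $D_V$ has purely singular continuous spectrum on $\mathbb R\setminus[-m,m]$.*

**Corollary.** *For $d\ge4$, the bound (1.1) guarantees that $H_V$ has a.c. spectrum if and only if $\rho\ge1$.*

Theorem B also removes the a.c. spectrum under the condition $\int|x|^{1-d+\sigma}V^2<\infty$ for every $\sigma\in[0,1)$ when $d\ge4$, and for every $\sigma\in[0,1/2)$ when $d=2,3$. It shows that the derivative hypothesis of [AI] cannot be dropped in any dimension $d\ge2$.

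The exponent $110$ is not optimized. The range $3/4\le\rho<1$ for $d=2,3$ remains open, and we do not prove a Dirac version of Theorem A.

### Methods

Theorem A follows the scheme of [IS, AI], in which a weighted radial commutator estimate is closed by a Rellich-type theorem. Our weights also depend on retarded time, so the estimate is averaged in energy. They combine the $r^p$ multiplier of Dafermos and Rodnianski [DR] with a weight of Alinhac's type [Al].

For Theorem B, the starting point is that a potential of size $v$ and length $R$ can reflect a band of energies of width about $v^2R$. This explains the exponent $1/2$ on the line. In higher dimensions we first *sort the outgoing wave by energy* into disjoint beams, using a tree of very weak junctions. Each beam then meets its own narrow-band mirror.

A transverse direction holds almost $R^{1/2}$ beams. With two directions to hold the beams and a third to operate the junctions, we get almost $R$ bands, so $v$ can be almost $1/R$.

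Focusing waves onto reflectors is the idea of [BY]. Our mirror is a chirped Wigner–von Neumann (Bragg) grating, and the category argument follows [S1]. The energy-sorting tree is the new ingredient.

**Notation.** We write $r=|x|$, $n=d-1$ and $\omega=x/r\in\mathbb S=\mathbb S^n$. With $c_d=n(n-2)/4$,
$$r^{n/2}(-\Delta)r^{-n/2}=-\partial_r^2-r^{-2}(\Delta_{\mathbb S}-c_d).$$
The notation of Section 2 is local to that section.

## 2. Proof of Theorem A

By dilation, it suffices to find an absolute $\varepsilon_0\in(0,1/10)$ such that $\varepsilon_V<\varepsilon_0$ implies that the spectrum near energy $1$ is purely a.c. Fix $f\in C_c^\infty$. Choose $R\ge1$ so that $\operatorname{supp}f\subset B_R$ and $\tilde V=V+c_dr^{-2}$ satisfies $|\tilde V|\le\varepsilon_0/r$ for $r\ge R$. In this section, unmarked norms are those of $L^2(\mathbb S)$.

**Step 1: a compactness estimate.** Suppose $k\in[1/2,2]$, $(H_V-k^2)u=0$, and $\int_{r>R}r^{-3/4}|u|^2dx<\infty$. We claim that $u=0$.

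By elliptic estimates, $\nabla u$ has the same integrability. Put $\psi=r^{n/2}u$ and consider Kato's functional
$$K=\|\psi'\|^2+k^2\|\psi\|^2-r^{-2}\|\nabla_{\mathbb S}\psi\|^2.$$
For $\sigma\in\{1/4,1\}$ and $r>R$, the equation gives
$$(r^\sigma K)'\ge r^{\sigma-1}\big(\sigma\|\psi'\|^2+\sigma k^2\|\psi\|^2-2\varepsilon_0\|\psi\|\|\psi'\|\big)\ge cr^{\sigma-1}\|\psi\|^2.$$
Since $\int_R^\infty r^{-3/4}|K|dr<\infty$, the case $\sigma=1/4$ forces $K\le0$. The case $\sigma=1$ then gives $u\in L^2$. By Kato's theorem [Ka, FHHH], $H_V$ has no eigenvalue above $\varepsilon_V^2$. Hence $u=0$.

It follows that for each $\eta>0$ there are $R_1>R$ and $C_\eta$ such that
$$\|u\|^2_{H^2(B_R)}\le\eta\int_{R<r<R_1}r^{-3/4}|u|^2dx+C_\eta\tag{2.1}$$
whenever $k\in[1/2,2]$ and $(H_V-k^2)u=f$ in $B_{R_1}$. Otherwise, take counterexamples with $R_1,C_\eta\to\infty$ and normalize them in $H^2(B_R)$. They are bounded in $L^2_{\rm loc}$, so by the equation a subsequence converges in $H^2_{\rm loc}$. Its limit is nonzero and contradicts the claim.

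**Step 2: an outgoing wave.** For $L>R$, let
$$H_L=-\Delta+V1_{r<L},\qquad u_k=(H_L-k^2-i0)^{-1}f.$$
From now on $\tilde V$ is formed with the truncated potential, and constants are independent of $L$ unless stated otherwise.

We use standard facts about compactly supported potentials. The positive spectrum of $H_L$ is purely a.c., and $u_k$ is smooth in $k>0$ and has the Sommerfeld expansion at infinity.

Fix a real $\chi\in C_c^\infty(1/2,2)$ equal to $1$ near $1$, and set
$$u(t)=\int e^{-ikt}\chi(k)u_k\,dk,\qquad Y=\int\chi(k)^2\|u_k\|_{H^2(B_R)}^2dk<\infty.$$
Then $u_{tt}+H_Lu=\hat\chi(t)f$, where $\hat\chi(t)=\int e^{-ikt}\chi\,dk$. Our goal is to bound $Y$ uniformly in $L$.

For every $N$ we have
$$\|u(t)\|_{H^2(\mathbb R^d)}+\|u_t(t)\|_{H^2(\mathbb R^d)}\le C_N(1+\max(-t,0))^{-N}.\tag{2.2}$$
To see this, write $u(t)=m_t(H_L)f$ with $m_t(\lambda)=\int e^{-ikt}\chi(k)(\lambda-k^2-i0)^{-1}dk$. For $\lambda\notin[1/8,8]$, integration by parts gives $m_t(\lambda)=O(\langle\lambda\rangle^{-1}\langle t\rangle^{-N})$. For $\lambda=\kappa^2\in[1/8,8]$,
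$$m_t(\lambda)=i\int_0^\infty e^{-i\kappa t'}\,\widehat{\chi_\kappa}(t-t')\,dt',\qquad\chi_\kappa(k)=\frac{\chi(k)}{\kappa+k}.$$
The same applies to $u_t$, and (2.2) follows.

Put $\phi(\tau,r,\omega)=r^{n/2}u(\tau+r,r\omega)$. For $r>R$,
$$2\phi_{\tau r}-\phi_{rr}-r^{-2}\Delta_{\mathbb S}\phi+\tilde V\phi=0.$$
Let $\Gamma=r^{-2}\|\nabla_{\mathbb S}\phi\|^2$ and $\mathcal F=\|\phi_\tau\|^2-\operatorname{Re}\langle\phi_r,\phi_\tau\rangle$. Pairing the equation with $\phi_r$ and with $\phi_\tau$ gives
$$\partial_\tau\|\phi_r\|^2+\tfrac12\partial_r(\Gamma-\|\phi_r\|^2)+\Gamma/r=-\operatorname{Re}\langle\tilde V\phi,\phi_r\rangle,\tag{2.3}$$
$$\partial_r\mathcal F+\tfrac12\partial_\tau\big(\|\phi_r\|^2+\Gamma+\langle\tilde V\phi,\phi\rangle\big)=0.\tag{2.4}$$
By the Sommerfeld expansion, $\phi$, $\phi_\tau$, $\nabla_{\mathbb S}\phi$ and $r^2\phi_r$ are $O_{L,N}(\langle\tau\rangle^{-N})$ for large $r$. This justifies the integrations below and removes the boundary terms at infinity.

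**Step 3: the weights.** Let $s=1+|\tau|$. Put $\mu=1$ for $\tau\ge0$ and $\mu=s$ for $\tau<0$. Define
$$a=\mu r^{1/4}\Big(1+\frac rs\Big)^{1/4},\quad p=\frac ar\Big(1+\frac rs\Big),\quad w=\frac ar\Big(1+\frac rs\Big)^{-1},\quad b=\frac1{100}\int_r^\infty w\,dr'.$$
Direct calculation gives
$$\frac a{4r}\le a_r\le\frac a{2r},\qquad -a_\tau\ge\frac{ar}{4s(r+s)},\qquad |w_\tau|\le\frac{2w}s,\qquad\int_r^\infty w\,dr'\le\frac{2as}r.$$
Hence, for $r\ge1$,
$$-a_\tau+\tfrac12a_r\ge\frac p{16},\qquad|b_\tau|\le\frac a{25r},\qquad w\le\frac ar=\sqrt{pw}\le p,\qquad\frac a{r^2}\le2w.\tag{2.5}$$

Multiply (2.3) by $a$ and (2.4) by $b$, add, and integrate over $\tau\in\mathbb R$, $r>R$:
$$\begin{aligned}&\iint\Big[\big(-a_\tau+\tfrac12a_r-\tfrac12b_\tau\big)\|\phi_r\|^2+\big(\tfrac ar-\tfrac12a_r-\tfrac12b_\tau\big)\Gamma+\tfrac w{100}\mathcal F\Big]\\&\qquad=\iint\Big[-a\operatorname{Re}\langle\tilde V\phi,\phi_r\rangle+\tfrac12b_\tau\langle\tilde V\phi,\phi\rangle\Big]+\int_{r=R}\Big[\tfrac a2(\Gamma-\|\phi_r\|^2)+b\mathcal F\Big]d\tau.\end{aligned}$$

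The boundary term is at most $C(1+Y)$. Indeed, the energy identity in $B_R$ gives, at $r=R$ and $t=\tau+R$,
$$\mathcal F=-\partial_\tau\Big[\frac12\int_{B_R}(|u_t|^2+|\nabla u|^2+V|u|^2)+\frac n{4R}\|\phi\|^2\Big]+\operatorname{Re}\int\hat\chi f\,\bar u_t\,dx.$$
Integrate by parts in $\tau$, and use $a+|b_\tau|\le C\mu$ at $r=R$. The source term and the region $\tau<0$ contribute $O(1)$ by (2.2). The region $\tau\ge0$ contributes $O(Y)$ by the trace theorem and Plancherel's theorem.

By (2.5), we obtain
$$\iint\Big(\frac p{32}\|\phi_r\|^2+\frac w{200}\|\phi_\tau\|^2\Big)\le\varepsilon_0\iint\big(\sqrt{pw}\,\|\phi\|\|\phi_r\|+w\|\phi\|^2\big)+C(1+Y).$$
Because of the support of $\chi$, the function $\phi$ is the convolution in $\tau$ of $\phi_\tau$ with a fixed Schwartz function. Also $w(\tau,r)\le(1+|\tau-\tau'|)^4w(\tau',r)$. Therefore $\iint w\|\phi\|^2\le C_0\iint w\|\phi_\tau\|^2$ with $C_0$ absolute. For a sufficiently small absolute $\varepsilon_0$, we conclude that
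$$\iint w\|\phi\|^2\le C(1+Y).\tag{2.6}$$

**Step 4: conclusion.** Let $L>R_1$. If $r\le R_1\le|\tau|$, then $w\ge r^{-3/4}/2$. The region $r,|\tau|\le R_1$ is controlled by (2.2). Thus (2.1), Plancherel's theorem and (2.6) give
$$Y\le C\eta(1+Y)+C_\eta',$$
with $C$ independent of $\eta$. Taking $\eta$ small bounds $Y$ uniformly for large $L$.

The spectral densities $\pi^{-1}\operatorname{Im}\int\bar fu_k\,dx$ of $f$ for $H_L$ are therefore bounded in $L^2$ on a fixed neighbourhood of $1$. These spectral measures converge weakly to that of $f$ for $H_V$, which is consequently a.c. there. Since $C_c^\infty$ is dense, Theorem A follows. ∎

## 3. Theorem B: reduction and setup

We treat the two operators together.

* In the Schrödinger case, let $\mathcal H_V=H_V$, $g(e)=1$, $\xi=1$ and $\iota_eu=u$.
* In the Dirac case, let $\mathcal H_V=D_V-m$ and $g(e)=e+2m$. Let $\xi$ be a unit spinor with $\beta\xi=\xi$, and put $\iota_eu=(gu-i\alpha\cdot\nabla u)\xi$.

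Let $I$ be a compact interval on which $eg(e)>0$, and put $k=k(e)=\sqrt{eg(e)}$. Then $k'\ne0$ on $I$. In both cases,
$$(\mathcal H_V-e)\iota_eu=(P_eu)\xi,\qquad P_e=-\Delta-k^2+gV,\tag{3.1}$$
and $\|\iota_eu\|\le C(\|u\|+\|P_eu\|)$.

**Proposition 1.** *Let $V_0,f\in C_c^\infty$ with $V_0$ real, let $\epsilon>0$, and let $\mathcal U$ be a neighbourhood of $0$ in $\mathcal X$. There are $V_1\in C_c^\infty\cap\mathcal U$ and a compact $G\subset I$ such that, for $V=V_0+V_1$,*
$$|I\setminus G|<\epsilon,\qquad\|1_G(\mathcal H_V)f\xi\|<\epsilon.\tag{3.2}$$

**Proposition 1 implies Theorem B.** The set of $V\in\mathcal X$ for which (3.2) holds with some compact $G$ is open, because the measure of a closed set is upper semicontinuous under weak convergence. It is dense by the proposition, since $C_c^\infty$ is dense in $\mathcal X$.

Intersect these sets over $\epsilon=2^{-l}$, intervals $I$ with rational endpoints, a countable $L^2$-dense set of $f$, and a basis of spinors $\xi$. For $V$ in the intersection, the set $\liminf_lG_l$ has full Lebesgue measure in $I$ and is null for the spectral measure of $f\xi$.

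The intervals $I$ cover the essential spectrum apart from its thresholds. So every $f\xi$ is orthogonal to the a.c. subspace. For $H_V$, that subspace is therefore zero. For $D_V$, it is a reducing subspace on which $\beta=-1$. If $\Psi$ lies in it and in the operator domain, then $\alpha\cdot\nabla\Psi$ takes values in both eigenspaces of $\beta$. Hence it vanishes, and $\Psi=0$.

Finally, the potentials with no eigenvalue in a given closed interval form a $G_\delta$ set [S1, Theorem 1.1]. For our intervals $I$ this set contains $C_c^\infty$, by Rellich's theorem and unique continuation. In the Dirac case these are applied to the upper components, which solve $P_eu=0$. Baire's theorem completes the proof. ∎

### Parameters

We shall choose, in this order, a compact set $\mathcal K$ (in Section 6), a profile $\chi$, a large number $M_0$, and a large integer $J$. Constants $C,c$ may depend on the data, $\mathcal K$ and $\chi$, but not on $M_0$, $J$, or the level $j\in\{0,\dots,J\}$.

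* For $d\ge4$, put $\nu=2$ and $M_j=M_0(j+1)^2$.
* For $d=2,3$, put $\nu=1$ and $M_j=M_02^{\eta j}$, where $\eta=(3/4-\rho)/100$.

In both cases define
$$\theta=M_J^{-50},\qquad R_j=\theta^{-2}4^jM_j^3,\qquad\delta_j=2^{-\nu j}.$$
Then $\sum_jM_j^{-1}\le C/M_0$ and $4\le R_{j+1}/R_j\le256$.

### Cells

Use the chart
$$\omega=(\sin y_1,\ \cos y_1\,\omega'(y_2,\dots,y_n)),$$
where $\omega'$ is a normal coordinate chart on $\mathbb S^{n-1}$, and $\omega'=1$ if $n=1$. We call $\nu$ of the coordinates *active*: $y_1$ if $d=2$; $y_2$ if $d=3$; and $y_2,y_3$ if $d\ge4$.

The root cell is $Q_0=\{|y_i|<\theta/2\text{ for all }i\}$. Each cell has $2^\nu$ children, obtained by halving it in the active directions. On a cell $Q$ of level $j$ we use the coordinates
$$y_i=y_i^Q+\theta\ell_iz_i,\qquad z\in\square=(-\tfrac12,\tfrac12)^n,$$
where $\ell_i=2^{-j}$ for active $i$ and $\ell_i=1$ otherwise. Write $z=(z',z'')$, with $z'$ the active part. In every dimension,
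$$4^j\delta_j\ell_1\ge1.\tag{3.3}$$
The profile is a function $\chi\in C_c^\infty(\square;[0,1])$, and we put $\chi_Q=2^{\nu j/2}\chi(z)$.

The children of a cell have centres $z'=c_i\in\{\pm1/4\}^\nu$. Fix a unit vector $\mathbf n\in\mathbb R^\nu$ and an ordering of the children such that $\mathbf n\cdot c_i$ is strictly increasing in $i$.

### Bands

Divide $I$ into $2^{\nu j}$ intervals of equal length in the variable $1/e$. These are the *bands* of level $j$, and their lengths are comparable to $\delta_j$. On each band, let $\lambda\in[0,1]$ be the coordinate that is affine and increasing in $1/e$.

Pair $I$ with $Q_0$. Inductively, pair the $i$-th child of a band, in order of increasing $\lambda$, with the $i$-th child of its cell.

The *core* of a level $j$ band is the set where $\operatorname{dist}(\lambda,2^{-\nu}\mathbb Z)\ge1/M_j$. Let $G_0$ be the compact set of energies that lie in a core at every level $j<J$. Then $|I\setminus G_0|\le C/M_0$.

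### The size of the potential

Each cell $Q$ of level $j$ will carry a real potential satisfying
$$V_Q\in C_c^\infty(\{R_j<r<2R_j,\ \omega\in Q\}),\qquad|\nabla^lV_Q|\le C_lM_j^{53}R_j^{-1/2-\nu/4}\quad(l\ge0).\tag{3.4}$$
For $d\ge4$ we have $M_j^{53}\le CM_0^{53}\log^{106}R_j$. For $d=2,3$ we have $M_j^{53}\le M_0^{53}R_j^{27\eta}$. Moreover, $R_0\to\infty$ as $J\to\infty$. Hence any sum of disjointly supported rotated copies of these potentials tends to $0$ in $\mathcal X$ as $J\to\infty$.

## 4. The junction

**Lemma 2.** *Let $Q$ be a cell of level $j<J$, and write $R,M,\delta$ for $R_j,M_j,\delta_j$. There is a potential $V_Q$ satisfying (3.4) with the following property. Let $e$ lie in the core of the band of $Q$, and let $Q'$ be the child of $Q$ whose band contains $e$. There is a smooth function $u_e$ on $\{r>0\}$, supported in the cone over $Q$ and smooth in $e$, such that*
$$u_e=r^{-n/2}e^{ikr}\chi_Q\quad(r\le R),\qquad u_e=e^{i\gamma_j(e)}r^{-n/2}e^{ikr}\chi_{Q'}\quad(r\ge2R),$$
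*with $\gamma_j(e)$ real. With $F_e=(-\Delta-k^2+gV_Q)u_e$ and $L^2$ norms over $R_j<r<R_{j+1}$,*
$$\|u_e\|\le C\theta^{n/2}R^{1/2},\qquad\|F_e\|+R^{-1}\|\partial_eF_e\|\le C\theta^{n/2}M^{-1}R^{-1/2}.\tag{4.1}$$

**Proof.** Put $s=r/R$ and $u_e=2^{\nu j/2}r^{-n/2}e^{ikr}v(s,z)$. The operator $R(-\Delta-k^2+gV_Q)$ then acts on $v$ as $\mathcal P=\mathcal L+gRV_Q$, where
$$\begin{aligned}\mathcal L&=-2ik\partial_s-R^{-1}\big(\partial_s^2+s^{-2}(\Delta_{\mathbb S}-c_d)\big)\\&=-2ik\partial_s-M^{-3}s^{-2}(\Delta_{z'}+4^{-j}\Delta_{z''})+\theta\mathcal L'.\end{aligned}\tag{4.2}$$
Here $\mathcal L'$ has order two, and its coefficients are bounded with all their $(s,z)$-derivatives.

Since $(R\delta)^{-1}\le\theta^2\le M^{-100}$, the bounds (4.1) follow from these bounds in $L^2(ds\,dz)$:
$$\|v\|\le C,\qquad\|\mathcal Pv\|\le C/M,\qquad\|\delta\partial_e(\mathcal Pv)\|\le CM^{50}.\tag{4.3}$$
We write $h=\mathcal O(T)$ if
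$$|\nabla_{s,z}^l(\delta\partial_e)^qh|\le C_lTM^{10(l+q)}\qquad(l\ge0,\ q=0,1).$$

We first steer the beams with a fictitious energy-dependent potential. We then reproduce its effect with a true potential.

**Step 1: steering.** Choose four successive disjoint closed intervals in $(1,2)$. On them, using fixed smooth monotone interpolations, change a width $w(s)$ and a centre $c(s,\lambda)\in\mathbb R^\nu$ as follows. Initially $w=1$ and $c=0$.

1. Shrink $w$ to $1/(10M)$.
2. Move $c$ to $\lambda\mathbf n/4$.
3. Move $c$ along a segment to $c_i$, where $e$ belongs to the $i$-th child band.
4. Expand $w$ to $1/2$.

With dots denoting $s$-derivatives, define
$$a=w^{-\nu/2}\chi\Big(\frac{z'-c}w,z''\Big),\qquad\varphi=s^2\Big(\dot c\cdot(z'-c)+\frac{\dot w}{2w}|z'-c|^2\Big)+\varphi_0(s,\lambda).$$
These satisfy the transport equation
$$2a_s+2s^{-2}\nabla_{z'}\varphi\cdot\nabla_{z'}a+s^{-2}(\Delta_{z'}\varphi)a=0.$$
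Choose $\varphi_0$, vanishing for $s\le1$, so that $Y=2\varphi_s+s^{-2}|\nabla_{z'}\varphi|^2$ vanishes at $z'=0$. Then $Y=0$ outside the four moves.

Put $U=-eM^3Y$ and $h^0=ae^{ikM^3\varphi}$. Since $ge=k^2$, formula (4.2) gives
$$(\mathcal L+gU)h^0=-M^{-3}s^{-2}e^{ikM^3\varphi}(\Delta_{z'}+4^{-j}\Delta_{z''})a+\theta\mathcal L'h^0.\tag{4.4}$$
We have $\|h^0\|\le C$ and $h^0=\mathcal O(M)$. The right side of (4.4) has norm at most $C(M^{-1}+\theta M^{21})\le C/M$.

On each child band, $\nabla_{z'}\varphi$ is affine in $\lambda$. The same is true of $\nabla_{z'}Y=2(\partial_s+\dot w/w)\nabla_{z'}\varphi$, and hence of $Y$. Since $\lambda$ is affine in $1/e$, the function $U$ is *affine in $e$* on each child band.

During moves 1 and 2, a single affine formula serves the whole band. During move 3, beams from different child bands are at distance at least $1/(4M)$ from each other in the direction $\mathbf n$, by the definition of the core and the ordering of the $c_i$. During move 4 they lie in fixed compact subsets of different child cells.

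We may therefore patch the formulas with cutoffs at scale $1/M$. Let $e_0$ be the midpoint of the band. We obtain real functions $U_0,U_1$, independent of $e$, such that
$$U=U_0+\frac{e-e_0}\delta U_1\quad\text{on }\operatorname{supp}h^0,\qquad U_0,U_1=\mathcal O(M^5).$$

Take nonnegative cutoffs $\zeta_0\in C_c^\infty(1,2)$ and $\zeta_1\in C_c^\infty(\square)$, with $\zeta_0=1$ on the four moves and $\zeta_1=1$ on all the beams. For large $M_0$ we have $|U_1|\le M^6/2$, so
$$\Xi=\zeta_0^2\zeta_1^2(M^6-U_1)$$
has a smooth square root of class $\mathcal O(M^3)$. Put
$$\tilde U=\zeta_1U_0-\frac{e-e_0}\delta\,\Xi,\qquad h=h^0\exp\Big(\frac{igM^6(e-e_0)}{2k\delta}\int_1^s\zeta_0^2\Big).$$
On the beam, $\tilde U-U$ depends only on $s$ and $e$, and the new phase compensates for it. Thus
$$h=\mathcal O(M),\qquad\|h\|\le C,\qquad\|(\mathcal L+g\tilde U)h\|\le C/M.\tag{4.5}$$
The function $h$ has the required form for $s\le1$ and for $s\ge2$.

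**Step 2: a detuned grating.** Set
$$\vartheta=\theta M^{40},\qquad\Omega=R\vartheta^2,\qquad X=\Omega\delta=M^{83}4^j\delta,$$
$$\Phi(x)=|x-\vartheta R\mathbf e_1|-|x|.$$
In our coordinates, $\Phi/\Omega$ is a smooth function of $(s,y_1/\vartheta,\vartheta)$, equal to $\frac1{2s}-y_1/\vartheta+O(\vartheta^2)$. Since $|\nabla(\Phi+r)|=1$,
$$R|\nabla\Phi|^2=-2\Phi_s=:\Omega\Gamma,\qquad\Gamma=s^{-2}+O(\vartheta^2).$$
Consequently, for real $\kappa$,
$$e^{-i\kappa\Phi}\mathcal Le^{i\kappa\Phi}=\mathcal L+\kappa(\kappa-k)\Omega\Gamma+\kappa\mathcal T,\tag{4.6}$$
where
$$\mathcal T=-iR^{-1}\big(2\Phi_s\partial_s+2s^{-2}\Phi_{y_1}\partial_{y_1}+\Phi_{ss}+s^{-2}\Delta_{\mathbb S}\Phi\big).$$
The only angular direction in which $\mathcal T$ differentiates is $y_1$. Its coefficients in the variables $(s,z)$ are therefore $\mathcal O(M^{40}/\ell_1)$.

Put
$$\Lambda=M^7\delta,\qquad k_*=\sqrt{k(e_0)^2+\Lambda},\qquad\psi(e)=\frac{g(e)}{k_*^2-k(e)^2}.$$
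Then $k_*\le CM^4$, and $k_*^2-k^2\asymp\Lambda$ on the band. The derivative $\psi'$ equals $(k_*^2-k^2)^{-2}$ in the Schrödinger case and $(k_*^2+g^2)(k_*^2-k^2)^{-2}$ in the Dirac case. In both cases,
$$\psi'\ge c\Lambda^{-2},\qquad|\psi|\le C\Lambda\psi',\qquad|\psi''|\le C\Lambda^{-1}\psi'.$$

Define
$$V_Q=R^{-1}\big(W+2A\cos(k_*\Phi)\big),\qquad A=\Big(\frac{\Omega\Gamma\,\Xi}{2\delta\psi'(e_0)}\Big)^{1/2},\qquad W=\zeta_1U_0+\frac{\Xi\,\psi(e_0)}{\delta\psi'(e_0)}.$$
This potential does not depend on $e$. We have $A=\mathcal O(M^{10}X^{1/2})$ and $W=\mathcal O(M^{13})$. Taylor's formula gives
$$\Big|W-\frac{2A^2\psi(e)}{\Omega\Gamma}-\tilde U\Big|\le CM^6\frac\delta\Lambda=\frac CM.\tag{4.7}$$

Since $4^j\delta\le R^{1-\nu/2}$, the bound (3.4) holds for $l=0$. It also holds for $l\ge1$. Indeed, each $x$-derivative of $A$ or $W$ costs at most $CM^{10}2^j/(R\theta)\le C$, and all derivatives of $k_*\Phi$ of positive order are $O(k_*\vartheta)=O(1)$.

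**Step 3: correctors.** Consider finite formal sums $\sum_ph_pe^{ipk_*\Phi}$. By (4.6), $\mathcal P$ acts on them as $\mu+\mathcal N$, where on the $p$-th term
$$\mu=\mu_p=pk_*(pk_*-k)\Omega\Gamma,\qquad\mathcal N=\mathcal L+pk_*\mathcal T+gW+gA(e^{ik_*\Phi}+e^{-ik_*\Phi}).$$
Here $\mathcal L$ and $\mathcal T$ act on the coefficient $h_p$. For $p\ne0$ we have $pk_*(pk_*-k)\ge(k_*^2-k^2)/2$, so $\mu_p^{-1}=\mathcal O(X^{-1})$.

Let $\Pi$ delete the term $p=0$, and put $\mathcal R=-\mu^{-1}\Pi\mathcal N$. By (3.3), $X\ge X\ell_1\ge M^{80}$. Therefore $\mathcal N$ multiplies $\mathcal O$-bounds by at most
$$M^{20}+M^{54}/\ell_1+M^{10}X^{1/2}\le 3XM^{-26},$$
and $\mathcal R$ multiplies them by $M^{-26}$.

Set $v=\sum_{i=0}^K\mathcal R^ih$. The corrections are supported in $\operatorname{supp}h\cap\operatorname{supp}A$, so $v$ has the required form outside $1<s<2$. Also $\|v\|\le C$. The sum telescopes to give
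$$\mathcal Pv=(\mathcal L+gW)h+gA(v_1+v_{-1})+\Pi\mathcal N\mathcal R^Kh,\tag{4.8}$$
where $v_{\pm1}$ are the coefficients of $e^{\pm ik_*\Phi}$ in $v$.

The coefficients of $\mathcal Rh$ are $-gAh/\mu_{\pm1}=\mathcal O(M^{11}X^{-1/2})$. Their contribution to the middle term of (4.8) is
$$-g^2A^2(\mu_1^{-1}+\mu_{-1}^{-1})h=-g\,\frac{2A^2\psi(e)}{\Omega\Gamma}\,h.$$
By (4.5) and (4.7), the sum of this and the first term of (4.8) has norm at most $C/M$. The terms $\mathcal R^ih$ with $i\ge2$ contribute $\mathcal O(M^{21-26})$ to the middle term.

The last term of (4.8) has coefficients $\mathcal O(XM^{-26K})$. We have $X=M^{83}$ if $d\ge4$, and $X\le M^{83+1/\eta}$ if $d=2,3$. So a fixed $K$, depending only on $d$ and $\rho$, makes these coefficients $\mathcal O(M^{-1})$.

Finally, all coefficients in (4.8) are $\mathcal O(M^{21})$, and $k_*\Phi$ does not depend on $e$. This proves (4.3). ∎

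## 5. The mirror

In this section $R,M,\delta$ stand for $R_J,M_J,\delta_J$, so that $R=4^JM^{103}$. For large $J$,
$$M^2\delta^{3/2}R^{1/2}\le M^{54}2^{-J/2}\le1,\qquad M^2\delta^{1/2}\le1,\qquad\log R\le M.\tag{5.1}$$

**Lemma 3.** *Fix a band of level $J$ and a phase $\sigma\in\mathbb R$. There is a real $q\in C_c^\infty(R,2R)$, with $|q^{(l)}|\le C_lM(\delta/R)^{1/2}$ for all $l\ge0$, such that for every $e$ in the band there is a smooth real function $y_e$ with*
$$y_e=\cos(kr+\gamma_*(e)+\sigma)\quad(r\le R),\qquad y_e=0\quad(r\ge2R),$$
$$\|y_e\|_{L^2(R,2R)}\le CR^{1/2},\qquad\|(-\partial_r^2-k^2+gq)y_e\|_{L^2}\le CM^{-1}R^{-1/2}.$$
*The phase $\gamma_*$ is continuous and does not depend on $\sigma$.*

**Proof.** On the band, $k$ ranges over an interval $[k_0,k_0+\delta']$ with $\delta'\asymp\delta$. Put $\tau=3\delta'/R$, and define $\Psi$ by
$$\Psi(R)=\sigma,\qquad\Psi'(r)=k_0-\delta'+\tau(r-R).$$
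Let $q_0=\operatorname{sgn}(g)M(\delta/R)^{1/2}$. Take $q=q_0\sin2\Psi$ on $[R+1,2R-1]$, and cut it off on the two remaining unit intervals.

The detuning $t(r)=k-\Psi'(r)$ vanishes at some $r_*\in[4R/3,5R/3]$. Put $\kappa=gq_0/(4k)$. For large $J$ we have $0<\kappa\le\delta'$. On $[R,r_*]$, solve the real-linear equation
$$b'=itb-\kappa\bar b,$$
with $b(r_*)>0$, normalized so that $|b(R)|=1$. Differentiation gives
$$\big(t|b|^2+\kappa\operatorname{Im}b^2\big)'=-\tau|b|^2,\qquad(\operatorname{Re}b^2)'=-2t\operatorname{Im}b^2-2\kappa|b|^2.$$
The first identity yields
$$\int_R^{r_*}|b|^2dr\le\frac{2\delta'+\kappa}\tau\le R.\tag{5.2}$$
On $[r_*-\kappa/(2\tau),r_*]$ we have $|t|\le\kappa/2$. There the second identity yields $\operatorname{Re}b(r)^2\ge b(r_*)^2e^{\kappa(r_*-r)}$. Since $\kappa^2/\tau\asymp M^2$, it follows from (5.1) and (5.2) that $b(r_*)\le C/R$.

Let $a=be^{i(\Psi-kr)}$. Then $a'=-\kappa e^{2i(\Psi-kr)}\bar a$, so $|a'|=\kappa|b|$ and $|a''|\le C\kappa\delta|b|$. Put
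$$y^0=\operatorname{Re}\Big[\Big(1-\frac{gq_0}{16ik^2}e^{2i\Psi}\Big)ae^{ikr}\Big].$$
We have
$$gq_0\sin(2\Psi)\operatorname{Re}(ae^{ikr})=\operatorname{Re}\Big[\frac{gq_0}{2i}e^{2i\Psi}(\bar ae^{-ikr}+ae^{ikr})\Big].$$
In $(-\partial_r^2-k^2+gq)y^0$, the first of these two terms cancels against $-2ika'e^{ikr}$. The second cancels, to leading order, against the third harmonic in $y^0$, because $(2\Psi'+k)^2-k^2=8k^2+O(\delta)$. What remains on $[R+1,r_*]$ is $O(\kappa\delta|b|)$.

On $[R,R+1]$, interpolate from $\operatorname{Re}(a(R)e^{ikr})$ to $y^0$. These two functions differ there by $O(\kappa)$ in $C^2$. On $[r_*-1,r_*]$, cut $y^0$ off to zero. Call the result $y_e$. By (5.1) and (5.2), its residual has norm at most
$$C(\kappa\delta R^{1/2}+\kappa+R^{-1})\le CM^{-1}R^{-1/2}.$$
Finally, $a(R)=b(R)e^{i(\sigma-kR)}$, and $b$ does not depend on $\sigma$. ∎

In a cell $Q$ of level $J$ we put $V_Q=q(r)\zeta_1(z)$. This satisfies (3.4), because $\delta=(M^{103}/R)^{\nu/2}$. Since $\|\Delta_{\mathbb S}\chi_Q\|\le C\theta^{n/2}RM^{-3}$, we obtain
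$$\big\|(-\Delta-k^2+gV_Q)(r^{-n/2}y_e\chi_Q)\big\|_{L^2(r>R)}\le C\theta^{n/2}M^{-1}R^{-1/2}.\tag{5.3}$$

## 6. Proof of Proposition 1

The errors of Lemma 2 occur on many different length scales. The following observation lets us estimate each on its own scale. Write $\mathbb T=\mathbb R/2\pi\mathbb Z$.

**Lemma 4.** *Let $\mathcal I\subset I$ be a finite union of disjoint intervals, each of length at least $1/R$. Let $F$ be a smooth Hilbert-space-valued function on $\mathcal I\times\mathbb T$ with*
$$\|\partial_\gamma^p(R^{-1}\partial_e)^qF(e,\gamma)\|\le\varepsilon R^{-1/2}\qquad(p,q\in\{0,1\}).$$
*Then, for any mutually orthogonal projections $E_i$ and any points $(e_i,\gamma_i)\in\mathcal I\times\mathbb T$,*
$$\sum_i\|E_iF(e_i,\gamma_i)\|^2\le C_I\varepsilon^2.$$

**Proof.** The one-dimensional Sobolev inequality, applied in each variable, gives
$$\sup\|E_iF\|^2\le CR\sum_{p,q\le1}\iint\|E_i\partial_\gamma^p(R^{-1}\partial_e)^qF\|^2de\,d\gamma,$$
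with $C$ absolute. Now sum over $i$. ∎

**Step 1: the inner solution.** We use stationary scattering theory for the real, compactly supported potential $gV_0$ (see [Me, Chapters 1–2]). For each $a_-\in C^\infty(\mathbb S)$, the equation $(-\Delta-k^2+gV_0)u=f$ has a solution which for large $r$ takes the form
$$u=r^{-n/2}\sum_\pm e^{\pm ikr}\big(a_\pm(\omega)+b_\pm(r,\omega)\big),\qquad a_+=S_ea_-+a_e^f.$$
Here $a_e^f$ is smooth and independent of $a_-$. The scattering matrix $S_e$ is a fixed unimodular multiple of the antipodal map plus an operator with smooth kernel. Everything depends smoothly on $e$ and $a_-$. The remainders $b_\pm$ are $O(1/r)$, and remain so under differentiation in $\omega$, in the parameters, and by $r\partial_r$.

The spectrum of $S_e$ is countable. Hence
$$\{(e,\gamma):e^{2i\gamma}\notin\operatorname{spec}S_e\}$$
is open and has full measure in $I\times\mathbb T$. On this set take
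$$a=2e^{i\gamma}(e^{2i\gamma}-S_e)^{-1}a_e^f\in C^\infty(\mathbb S),\qquad a_\pm=\tfrac12e^{\pm i\gamma}a.$$
This gives a solution
$$u^{\rm in}_{e,\gamma}=r^{-n/2}\Big(a_{e,\gamma}(\omega)\cos(kr+\gamma)+\sum_\pm e^{\pm ikr}b_\pm\Big).\tag{6.1}$$
Choose a compact subset $\mathcal K$ of this open set whose complement in $I\times\mathbb T$ has measure less than $\epsilon$. Multiply $a$, $b_\pm$ and $u^{\rm in}$ by a cutoff in $(e,\gamma)$ that equals $1$ on $\mathcal K$ and is supported in the open set. They are then smooth on all of $I\times\mathbb T$.

**Step 2: the outer solution.** Put a junction in every cell of level $j<J$ and a mirror in every cell of level $J$. For $e\in G_0$, concatenate the functions of Lemma 2 along the cells whose bands contain $e$. Multiply each by the phases accumulated at earlier levels. Call the result $u_e^+$, and set
$$\gamma(e)=\sigma+\gamma_*(e)-\sum_{j<J}\gamma_j(e),$$
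where $\sigma$ is the phase of the mirror in the last cell $Q$. Define
$$u_e^{\rm out}=\begin{cases}\operatorname{Re}(e^{i\gamma(e)}u_e^+),&r\le R_J,\\ r^{-n/2}y_e\chi_Q,&r\ge R_J.\end{cases}$$
This function is smooth for $r>0$ and vanishes for $r\ge2R_J$. For $r\le R_0$ it equals $r^{-n/2}\cos(kr+\gamma(e))\chi_{Q_0}$.

By Fubini's theorem, we can choose the mirror phases so that the compact set
$$G=\{e\in G_0:(e,\gamma(e))\in\mathcal K\}$$
satisfies $|G_0\setminus G|<\epsilon/2$. Then $|I\setminus G|<\epsilon$ for large $M_0$.

Place disjoint rotated copies $Q_0^l$ of the root cell, with centres $\omega_l$, so that they cover all but $o(1)$ of $\mathbb S$ as $\theta\to0$. To do so, use cubic lattices of mesh slightly larger than $\theta$ in small, almost isometric charts. There are $O(\theta^{-n})$ copies.

Let $V_1$ be the sum of the corresponding rotated copies of all the potentials $V_Q$. By (3.4), $V_1\in\mathcal U$ for large $J$. We also take $J$ so large that $V_0$ and $f$ are supported in $r<R_0/2$.

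**Step 3: gluing.** Let $\zeta$ be a fixed smooth function of $r/R_0$, equal to $0$ for $r\le R_0/2$ and to $1$ for $r\ge R_0$. For $e\in G$, put
$$u_e=(1-\zeta)u^{\rm in}_{e,\gamma(e)}+\zeta\sum_la_{e,\gamma(e)}(\omega_l)\,u_e^{{\rm out},l},$$
where the superscript $l$ denotes the rotated copy. Then $u_e\in C_c^\infty$, $\|u_e\|^2\le CR_J$, and
$$P_eu_e=f+F_e^{\rm in}+\sum_{j<J}F_e^j+F_e^J.$$
The errors are supported in $R_0/2\le r\le R_0$, in $R_j\le r\le R_{j+1}$, and in $r\ge R_J$, respectively. We estimate them in turn.

*The inner error.* Put $\tilde a=\sum_la(\omega_l)\chi_{Q_0^l}$. The error $F_e^{\rm in}$ is the value at $\gamma=\gamma(e)$ of the smooth family
$$1_{r<R_0}(-\Delta-k^2)\Big[\zeta\big(r^{-n/2}\tilde a\cos(kr+\gamma)-u_{e,\gamma}^{\rm in}\big)\Big].$$
As $J\to\infty$,
$$\|\tilde a-a\|_{L^2(\mathbb S)}\le C_{\mathcal K}\|1-\chi\|_{L^2(\square)}+o(1),\qquad R_0^{-1}\|\Delta_{\mathbb S}\tilde a\|_{L^2(\mathbb S)}\le CM_0^{-3},$$
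where $C_{\mathcal K}$ does not depend on $\chi$. The same bounds hold after differentiation in $e$ and $\gamma$. By (6.1), the family satisfies the hypothesis of Lemma 4 with $R=R_0$ and
$$\varepsilon=C_{\mathcal K}\|1-\chi\|_{L^2(\square)}+CM_0^{-3}+o(1).$$

*The junction errors.* Let $F_e$ be the residual from Lemma 2 at level $j$. Since $P_e$ has real coefficients, $F_e^j$ is a linear combination of the values at $\gamma=\gamma(e)$ of the two families
$$\sum_la_{e,\gamma}(\omega_l)(F_e)^l,\qquad\sum_la_{e,\gamma}(\omega_l)\overline{(F_e)^l}.$$
The coefficients of this combination have modulus $1/2$. Both families are defined on the union of the level $j$ cores, whose components have length at least $c\delta_j\ge1/R_j$. The rotated copies have disjoint supports. So by (4.1), Lemma 4 applies with $R=R_j$ and $\varepsilon=C/M_j$.

*The mirror error.* By (5.3), $\|F_e^J\|^2\le CM_J^{-2}R_J^{-1}$.

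**Step 4: the spectral estimate.** Partition $I$ into at most $CM_JR_J$ intervals $I_i$ of length at most $(M_JR_J)^{-1}$. Keep those that meet $G$, choose $e_i\in I_i\cap G$, and put $E_i=1_{I_i}(\mathcal H_V)$. By (3.1),
$$E_if\xi=E_i(\mathcal H_V-e_i)\iota_{e_i}u_{e_i}-E_iF_{e_i}^J\xi-E_iF_{e_i}^{\rm in}\xi-\sum_{j<J}E_iF_{e_i}^j\xi.$$
Each of the first two terms has squared norm at most $CM_J^{-2}R_J^{-1}$. These squares sum over $i$ to at most $C/M_J$. Apply Lemma 4 to the other terms, and use the triangle inequality in $\ell^2$. This gives
$$\|1_G(\mathcal H_V)f\xi\|\le C_{\mathcal K}\|1-\chi\|_{L^2(\square)}+\frac C{M_0}+o(1)\qquad(J\to\infty).$$
Choose $\chi$ close to $1$ in $L^2(\square)$, then $M_0$ large, and then $J$ large. The right side becomes smaller than $\epsilon$. This proves Proposition 1, and with it Theorem B. ∎
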